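# Rational maps with uncountably many orbits of complex Julia components

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cui and Peng showed that a rational map of fixed degree can have any finite number of orbits of Julia components other than points and Jordan curves. We show that in every degree $d\ge4$ a single rational map can have continuum many. Hence the Pilgrim–Tan theorem on disconnected Julia sets does not extend to all rational maps. We also construct full wandering Julia components that are not points, and a wandering Julia component all of whose iterates have infinitely many complementary components.

## 1. Introduction

A *Julia component* of a rational map $f$ is a connected component of its Julia set. Extending the terminology of [CP], call a grand orbit of Julia components *simple* if it consists of points or consists of Jordan curves, and *complex* otherwise. Let $N^*(f)$ be the number of complex grand orbits, and $N(f)$ the number of those that contain a cycle. A continuum is *full* if its complement is connected.

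### Previous results

- If $f$ is geometrically finite, every wandering Julia component is a point or a Jordan curve, and $N^*(f)=N(f)<\infty$ (Pilgrim–Tan [PT]).
- For all $d\ge3$ and $n\ge1$ there is a hyperbolic map of degree $d$ with $N^*(f)=N(f)=n$ (Cui–Peng [CP]). That paper asks whether the Pilgrim–Tan theorem holds for all rational maps.
- Wandering Julia components of polynomials are points (Qiu–Yin [QY], Kozlovski–van Strien [KS]). For any rational map, so are the wandering components that meet the boundary of a Fatou component (Zeng [Z]).
- A wandering component can have three or more complementary components for finitely many iterates [CPT]. This cannot last forever if at most one full wandering component contains critical values (Cui–Peng–Tan [CPT]), or if $f$ is cubic (Cui–Peng–Yang [CPY]). Gao, Xu and Yang [GXY] list the general case as a basic open problem.

To my knowledge, no map with $N^*(f)=\infty$ was known, and no wandering component was known that never becomes a point or a Jordan curve.

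### New results

**Theorem.**

**(a)** *For every $d\ge4$ there is a rational map $f$ of degree $d$ with $N^*(f)=2^{\aleph_0}$. More precisely, $f$ has continuum many grand orbits of wandering Julia components in which no member is locally connected.*

**(b)** *For every $d\ge6$ there is a rational map of degree $d$ with continuum many wandering Julia components all of whose forward images are full continua other than points.*

**(c)** *For every $d\ge26$ there is a rational map of degree $d$ with a wandering Julia component all of whose forward images have infinitely many complementary components.*

Part (a) replaces the finite number in the Cui–Peng theorem by the largest possible cardinal, and answers their question negatively. Part (b) shows that in Zeng's theorem the hypothesis cannot be replaced by fullness. Part (c) solves the existence problem studied in [CPT, CPY, GXY].

The new orbits are wandering. I do not decide whether the number $N(f)$ of complex *cycles* can be infinite, or whether (a) holds for $d=3$. The bounds 6 and 26 are not optimized.

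### Method

We first find a quadratic polynomial whose basin of infinity winds infinitely often around two points of its filled Julia set. This uses the iterated satellite bifurcations of Douady and Hubbard. The spiral shape of such Julia sets was described by Sørensen [So]; we prove the precise statement we need. A double cover branched at the two points turns this spiral into unbounded winding around an annulus, and such winding survives every later pullback.

The surgery in Section 4 is modelled on McMullen's Cantor set of circles [Mc] and on Godillon's cubic map [G], which is also the starting point of [CP].

Standard facts on conformal maps are taken from [Po]. We also use two elementary facts about a Julia component $X$.

- **(F1)** If $X$ is locally connected, so is $f(X)$.
- **(F2)** $X$ has at least as many complementary components as $f(X)$. This follows from the Riemann–Hurwitz formula; see [CPY, §2].

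## 2. Twisted maps

Write $\mathbb D_r=\{|\zeta|<r\}$ and $\mathbb D=\mathbb D_1$. For $p=(p_1,p_2)$ with $p_1\ne p_2$, put
$$J_p(\eta)=\frac{p_1+p_2}2+\frac{p_1-p_2}4\Big(\eta+\frac1\eta\Big).$$
This map has simple poles at $0,\infty$ and critical values $p_1,p_2$. The map $L\mapsto J_p(e^L)$ is a covering over $\mathbb C\setminus\{p_1,p_2\}$, with deck transformations $L\mapsto\pm L+2\pi ik$.

Call a bounded univalent map $\varphi:\mathbb D\to\mathbb C$ **twisted** if the continuous function
$$\arg\frac{\varphi(\zeta)-\varphi(0)}{\zeta}$$
is unbounded. A twisted map has no continuous extension to $\overline{\mathbb D}$.

**Lemma 1.** *Let $\varphi$ be twisted.*

1. *If $h$ is holomorphic and univalent on a round disc containing $\overline{\varphi(\mathbb D)}$, then $h\circ\varphi$ is twisted.*
2. *Let $p_1\neq p_2$ be radial limits of $\varphi$. Then there is a holomorphic $L$ on $\mathbb D$ with $J_p(e^L)=\varphi$ such that $\operatorname{Re}L$ is bounded, $\operatorname{Im}L$ is unbounded, and $e^{L/m}$ is twisted for every integer $m\ge1$.*

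*Proof.* (1) The quotient $(h(z)-h(z'))/(z-z')$ has a continuous logarithm on the product of the disc with itself. This logarithm is bounded on compact sets.

(2) The closure $\sigma$ of the image of the two radii is a Jordan arc from $p_1$ to $p_2$ through $b=\varphi(0)$. The radii cut $\mathbb D$ into two sectors, and $\arg(\varphi-b)$ is unbounded on one of them, say $S$.

The set $\{x:J_p(x^m)\in\sigma\}$ is a Jordan curve separating $0$ from $\infty$. Let $\Omega_m$ be its side containing $\infty$. Since $\varphi$ omits $p_1,p_2$, a lift $L$ exists, and $\operatorname{Re}L$ is bounded because $\varphi$ is. Replacing $L$ by $-L$ if necessary, assume $e^L(S)\subset\Omega_1$. Then $x=e^{L/m}$ is bounded and univalent, and maps $S$ into $\Omega_m$.

Factor
$$J_p(x^m)-b=Cx^m\prod_{k=1}^{2m}(1-x_k/x),\qquad x_1=e^{L(0)/m}.$$
Each $x_k$ lies on $\partial\Omega_m$, which near $x_k$ consists of two analytic arcs. Hence each $\arg(1-x_k/x)$ is bounded on the Jordan domain $\Omega_m$. On $S$ we obtain
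$$\arg(\varphi-b)=m\arg x+O(1),\qquad \arg(x-x_1)=\arg x+O(1).$$
So $\arg x$ and $\arg(x-x_1)$ are unbounded on $S$, while $\arg\zeta$ is bounded there. ∎

## 3. A quadratic polynomial with a spiral

Let $P_c(z)=z^2+c$ have connected filled Julia set $K_c$. Let $\Psi_c:\mathbb D\to\widehat{\mathbb C}\setminus K_c$ be the conformal map with $\Psi_c(\zeta)\sim1/\zeta$ at $0$. It is odd, and $P_c(\Psi_c(\zeta))=\Psi_c(\zeta^2)$.

**Proposition 2.** *There are $c$ with $K_c$ connected, $u\in K_c\setminus\{0\}$, and a twisted map $\xi$ such that $\xi(0)=0$ and $J_{(u,-u)}\circ\xi=\Psi_c$.*

Put $\ell_c(\zeta)=\log(\zeta\Psi_c(\zeta))$, with $\ell_c(0)=0$. For $\theta\in\mathbb R$, the curve
$$\gamma_\theta(\tau)=\ell_c(\tau e^{-2\pi i\theta})-\log\tau+2\pi i\theta,\qquad0<\tau<1,$$
is a logarithm of the external ray of angle $\theta$. These curves are pairwise disjoint, and $\gamma_{\theta+1/2}=\gamma_\theta+\pi i$.

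We use the basic theory of the quadratic family [DH, Mi]. Let $U_c$ denote the Fatou component containing $0$. The closure of a hyperbolic component is parametrized homeomorphically by the multiplier $\lambda\in\overline{\mathbb D}$. Inside the component, $U_c$ is a Jordan domain, and the Julia set and the closed external rays move continuously.

Call $c_*$ a *satellite parameter* if $P_{c_*}$ has a cycle, of period $k$ say, whose multiplier is a primitive $q$-th root of unity with $q\ge2$. Each point of the cycle then has exactly $q$ attracting petals. It is the landing point of finitely many rays (at least one), all fixed by $P_{c_*}^{kq}$. Let $z(c_*)$ be the point of the cycle that attracts $U_{c_*}$ under $P_{c_*}^{kq}$.

**Lemma 3.** *Let $c_*$ be a satellite parameter, and let the ray of angle $\theta$ land at $z(c_*)$. Let $z_c$ be the continuation of this periodic point, and put $\mu=(P_c^{kq})'(z_c)$. Let $c\to c_*$ with $\mu$ real and $\mu\ne1$. Then, for $c$ close to $c_*$:*

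1. *$U_c$ contains a fixed neighbourhood of $0$ and an attracting periodic point $\alpha_c\to z(c_*)$. If $\mu<1$, then $\alpha_c=z_c$. If $\mu>1$, then $\alpha_c$ has period $kq$ and multiplier $1-(q+o(1))(\mu-1)$.*
2. *The ray lands at a fixed point $y_c\in\partial U_c$ of $P_c^{kq}$. The landing point of $\gamma_\theta$ converges to its landing point for $c_*$.*
3. *There are connected sets $E_c\subset U_c$ with $\alpha_c,y_c\in\overline{E_c}$ and $\operatorname{diam}E_c\to0$.*

*Proof.* In a local coordinate $x$ centred at $z_c$ and holomorphic in $c$, the map $G=P_c^{kq}$ has the normal form
$$G(x)=\mu x\big(1-x^q/q+O(x^{q+1})\big).$$
In the coordinate $w=x^{-q}$ it becomes $w\mapsto\mu^{-q}\big(w+1+O(|w|^{-1/q})\big)$.

Let $\Sigma=\{|\arg w|<\pi/4\}$. Take $R$ large, and then $\mu$ real and close to $1$. Since $\Sigma$ is a convex cone, $G$ maps $R+\Sigma$ into itself, and the local inverse $G^{-1}$ maps $-R-\overline\Sigma$ into $-R-\Sigma$. In the $x$-plane these regions give $q$ attracting and $q$ repelling petals with vertex $z_c$. They are arbitrarily small when $R$ is large.

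For $c_*$, one attracting petal $S^+$ lies in $U_{c_*}$. Take a compact connected subset of $U_{c_*}$ that meets $S^+$ and contains a neighbourhood of $0$. Some iterate of $G$ maps it into $S^+$, and this persists for nearby $c$. Hence this set and $S^+$ lie in $U_c$.

If $\mu<1$, the vertex $z_c$ is attracting, so it lies in $U_c$. If $\mu>1$, the nonzero fixed points of $G$ satisfy $x^q\sim q(\mu-1)$. One of them lies in $S^+$, and it has the stated period and multiplier. This proves (1).

For $c_*$, a fundamental segment of the ray lies in a repelling petal $S^-$. This persists, so the whole tail of the ray stays in $S^-$. This gives the convergence in (2).

If $\mu>1$, all $G^{-1}$-orbits in $S^-$ tend to the vertex. Thus $y_c=z_c$, and we take $E_c=S^+$.

If $\mu<1$, the landing point $y_c$ is a repelling fixed point of $G$ in $S^-$. By the Schwarz lemma it attracts all $G^{-1}$-orbits in $S^-$. For $R'$ large, the connected set $E=S^-\cap\{\operatorname{Re}w<-R'\}$ lies in $U_c$ and meets $G^{-1}(E)$. Take $E_c=\bigcup_{n\ge0}G^{-n}(E)\subset S^-$. ∎

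**Lemma 4.** *Let $c_*$ be a satellite parameter for which $\gamma_\theta$ lands at a logarithm $b$ of $z(c_*)$. Then there are a satellite parameter $c'$ and an angle $\theta'>\theta+\frac12$ for which $\gamma_{\theta'}$ lands at a logarithm $b'$ of $z(c')$. The pair $(c',b')$ can be taken arbitrarily close to $(c_*,b)$.*

*Proof.* The function $\mu$ is holomorphic and nonconstant, so there is an arc of parameters ending at $c_*$ on which $\mu\downarrow1$. By Lemma 3, this arc lies in a hyperbolic component of period $n=kq$. Parametrize its closure by $c(\lambda)$, so that $c(1)=c_*$.

For $\lambda\in\mathbb D$, let $\alpha\in U=U_{c(\lambda)}$ be the attracting point. The ray of angle $\theta$ lands at the fixed point $\beta$ of $P_c^n$ on $\partial U$. Let $\chi:\overline{\mathbb D}\to\overline U$ be the Riemann map with $\chi(0)=0$ and $\chi(1)=\beta$. It is odd, and it depends continuously on $\lambda$ by Radó's theorem.

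Lift it to $\tilde\chi$ on $\{\operatorname{Re}w\le0\}$, so that $e^{\tilde\chi(w)}=\chi(e^w)$ and $\gamma_\theta$ lands at $\tilde\chi(0)$. Then $\gamma_{\theta+1/2}$ lands at $\tilde\chi(\pi i)$. Since the lifted rays are disjoint,
$$\text{if $\gamma_{\theta'}$ lands at $\tilde\chi(iy)$ with $y>\pi$, then }\theta'>\theta+\tfrac12.\tag{3.1}$$

*The position of $\alpha$.* The map $P_c^n|_U$ is conjugate to $x(x+\lambda)/(1+\bar\lambda x)$ on $\mathbb D$. Write $\lambda=re^{it}$ with $|t|<\pi/2$, and $r=2\kappa/(1+\kappa^2)$ with $0<\kappa<1$. This Blaschke product has critical point $-\kappa e^{it}$ and boundary fixed point $(1-\lambda)/(1-\bar\lambda)$. Moving these to $0$ and $1$ gives
$$\chi^{-1}(\alpha)=\kappa\,\frac{e^{it}-\kappa}{1-\kappa e^{it}}=\kappa e^{i\omega},\qquad\omega=t-2\arg(1-\kappa e^{it}).$$
Thus $\tilde\alpha(\lambda)=\tilde\chi(\log\kappa+i\omega)$ is a continuous logarithm of $\alpha$. It extends continuously to $r=1$, because $\alpha$ does and is nonzero there.

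Suppose $c(\lambda)$ approaches a satellite parameter as in Lemma 3. Beurling's estimate gives
$$\operatorname{diam}\chi^{-1}(E_c)\le C\left(\frac{\operatorname{diam}E_c}{\operatorname{dist}(0,\partial U)}\right)^{1/2}\longrightarrow0.$$
Let $\tilde y_c$ be the logarithm of $y_c$ close to $\tilde\alpha$. Lifting $\overline{E_c}$ and using $\kappa\to1$, we obtain
$$\tilde\chi^{-1}(\tilde y_c)-i\omega\longrightarrow0.\tag{3.2}$$

*The limit at $c_*$.* As $\mu\downarrow1$, Lemma 3 gives $t=o(1-r)$. Since $1-\kappa\ge1-r$, we get $\omega\to0$. Here $y_c=\beta$, so (3.2) forces $\tilde y_c=\tilde\chi(0)$. This point tends to $b$ by Lemma 3(2). Hence $\tilde\alpha(1)=b$.

*The new parameter.* Take $t=2\pi/q'$ with $q'$ a large integer. Then $c'=c(e^{it})$ is a satellite parameter close to $c_*$, and $b'=\tilde\alpha(e^{it})$ is close to $b$. Apply Lemma 3 at $c'$ along $c(re^{it})$ with $r\uparrow1$. This is the case $\mu<1$, so $e^{b'}=z(c')$. Also $\omega\to\pi$.

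By (3.2), each $\gamma_{\theta'}$ that lands at $b'$ for the parameter $c'$ lands, for $r$ near $1$, at a point $\tilde\chi(iy)$ with $y$ near $\pi$. The corresponding points of $\partial U$ form a union of cycles of $P_c^n$ that does not contain $\beta$. Since $P_c^n|_{\partial U}$ is conjugate to angle doubling, such a cycle meets both arcs of $\partial U\setminus\{\beta,-\beta\}$. Therefore $y>\pi$ for one of these rays, and (3.1) applies. ∎

*Proof of Proposition 2.* For $K_c$ connected and $u\in K_c\setminus\{0\}$, define on $\mathbb D$
$$y=\sqrt{1-u^2/\Psi_c^2},\qquad F_{c,u}=\ell_c+\log(1+y),\qquad \xi=u\zeta e^{-F_{c,u}},$$
with $y(0)=1$ and $F_{c,u}(0)=\log2$. Then $J_{(u,-u)}\circ\xi=\Psi_c$, so $\xi$ is univalent. It is bounded because its image is disjoint from that of the other lift $1/\xi$. It remains to make $\operatorname{Im}F_{c,u}$ unbounded.

Suppose $\gamma_\theta$ lands at $b$ and $u=e^b$. Put $\zeta_0=e^{-2\pi i\theta}$. We claim that
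$$F_{c,u}(\tau\zeta_0)\longrightarrow b-2\pi i\theta\qquad(\tau\to1).\tag{3.3}$$
The term $\ell_c$ has this limit, so we must show that $\log(1+y)\to0$. Consider
$$Y(\tau,r)=1-\frac{\Psi_c(r\zeta_0)^2}{\Psi_c(\tau r\zeta_0)^2}=1-\tau^2e^{2\ell_c(r\zeta_0)-2\ell_c(\tau r\zeta_0)}.$$
This extends continuously to $[0,1]^2$. It equals $0$ only for $\tau=1$ and equals $1$ only for $\tau=0$. So $\log(1+\sqrt Y)$ has a continuous branch equal to $\log2$ on $\tau=0$. On the side $\tau=1$ this branch takes values in $2\pi i\mathbb Z$, so it is constant. It vanishes at $r=0$, where $Y=1-\tau^2$. Taking $r=1$ proves (3.3).

Start with $c_0=-3/4$ and apply Lemma 4 repeatedly. We get $(c_n,b_n,\theta_n)$ with $\theta_n\ge\theta_0+n/2$. Put $u_n=e^{b_n}$. By (3.3) there is $\zeta_n\in\mathbb D$ such that
$$\operatorname{Im}F_{c,u}(\zeta_n)<\operatorname{Im}b_n-2\pi\theta_n+1\tag{3.4}$$
holds at $(c,u)=(c_n,u_n)$. The left side is continuous in $(c,u)$. Choose the successive perturbations so small that $(c_n,b_n)$ converges to some $(c,b)$ and every inequality (3.4) holds at $(c,e^b)$. The conditions "$K_c$ is connected" and "$u\in K_c$" are closed. So $c$ and $u=e^b$ have the required properties. ∎

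## 4. A model and its realization

Fix $c,u,\xi$ from Proposition 2, and write $P,K,\Psi$ for $P_c,K_c,\Psi_c$. Fix a pair $p$ of distinct radial limits of $\xi$. Put
$$Q=J_{(u,-u)}\ \text{ for part (a)},\qquad Q=J_{(u,-u)}\circ J_p\ \text{ for parts (b) and (c)}.$$
In both cases $Q$ has simple poles at $0$ and $\infty$.

Choose $0<\rho<1/10$ small, and then $\delta>0$ much smaller. Set
$$V=\{|z|\le\rho/\delta\},\qquad a_1=\delta^{2.05},\quad a_2=\delta^{3.3},\quad a_3=\delta^{3.75}.$$
Define $g_0=P\circ P$, and define $g_1$ on $\widehat{\mathbb C}\setminus K$ by
$$g_1(\Psi(\zeta))=Q(\zeta^4/a_1).$$
For part (c) only, we use two more maps:
$$g_2(\Psi(\zeta))=J_{v^0}\big((\zeta^4/a_2)^5\big),\qquad g_3(\Psi(\zeta))=J_{v^1}\big((\zeta^4/a_3)^5\big).$$
The parameter $v=(v^0,v^1)$ ranges over the open set $\Lambda\subset\mathbb C^4$ where each $v^k$ is a pair of points of $\operatorname{int}V$ at distance greater than $1$. Note that
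$$J_{v^k}(\eta)\in V\ \Longrightarrow\ \delta\le|\eta|\le1/\delta.\tag{4.1}$$

Let $A_j=g_j^{-1}(V)$. Up to errors that tend to $0$ with $\delta$, uniformly in $v$, the quantity $\log|\zeta^4|/\log\delta$ lies in
$$[0,1],\qquad[1.05,\,3.05],\qquad[3.1,\,3.5],\qquad[3.55,\,3.95]\tag{4.2}$$
on $A_0,A_1,A_2,A_3$ respectively, while $V$ corresponds to $[0,4]$. So the $A_j$ are disjoint compact subsets of $\operatorname{int}V$.

Define $g=g_j$ on $A_j$. Let $\mathcal K$ be the set of points whose $g$-orbit stays in $\bigcup A_j$ forever. Each component of $\mathcal K$ has an *itinerary*, the sequence of indices $j$ that it visits.

**Proposition 5.** *Let $d_0=4,6,26$ in cases (a), (b), (c) respectively. For every $d\ge d_0$, and every $v\in\Lambda$ in case (c), there are a rational map $f$ of degree $d$ and a homeomorphism $\Theta$ of $\widehat{\mathbb C}$ with the following property. If $X$ is a component of $\mathcal K$ whose itinerary is not eventually periodic, then $\Theta(X)$ is a wandering Julia component of $f$, and the sets $\Theta(g^n(X))$ form a subsequence of its orbit.*

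*Proof.* Let $\mathcal V=\{|z|\le10\}$ and $\mathcal O=\widehat{\mathbb C}\setminus\mathcal V$. We construct a quasiregular map $G$. We first define it on disjoint compact surfaces in $\operatorname{int}\mathcal V$, each of which is a branched cover of $\mathcal V$.

*Step 1: a quadratic piece.* The map $B(z)=2(z+1/z)+5$ has critical points $\pm1$, with $-1\mapsto1\mapsto9$. The set $B^{-1}(\mathcal V)$ is a closed annulus in $\{|z|<8\}$.

Using smooth cutoffs on the annuli $\rho\le|z\pm1|\le2\rho$, modify $B$ so that
$$B(-1+x)=1-2(x^2+c\delta^2),\qquad B(1+x)=9+2x^2\qquad(|x|\le\rho).$$
On these annuli $|B'|\ge3\rho$, and the modification changes the derivative by $O(\rho^2+\delta^2/\rho)$. So $B$ remains quasiregular of degree $2$. Put $G=B$ on $B^{-1}(\mathcal V)$.

With $T(z)=-1+\delta z$ and $T_1(z)=9+8\delta^4(z-c)$, we have
$$B\circ B\circ T=T_1\circ g_0\quad\text{on }V.$$
Let $\Delta_r=\{|z+1|\le r\}$, so that $T(V)=\Delta_\rho$. Let $\iota$ be the inverse branch of $B$ on $\Delta_{2\rho}$ with $\iota(-1)=-(3+\sqrt5)/2$.

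*Step 2: pieces near $9$.* Write $g_j=\hat g_j\circ g_0$ for $j\ge1$; that is, replace $\zeta^4$ by $\zeta$ in the formulas. For $j=2,3$, put $G=T\circ\hat g_j\circ T_1^{-1}$ on the annulus where this map takes values in $\mathcal V$. Each of these pieces has degree $10$.

For $j=1$, let $\Gamma$ be the boundary of the component of $\mathbb C\setminus\hat g_1^{-1}(V)$ that contains $V$. Since the pole of $Q$ at $\infty$ is simple, $\Gamma$ is a Jordan curve that $\hat g_1$ maps homeomorphically onto $\partial V$. Consider the map given by

- $T\circ\hat g_1\circ T_1^{-1}$ outside $T_1(\Gamma)$;
- $\iota\circ T\circ T_1^{-1}$ on $T_1(V)$;
- a quasiconformal homeomorphism, with matching boundary values, from the annulus between them onto $\widehat{\mathbb C}\setminus(\Delta_\rho\cup\iota\Delta_\rho)$.

The modulus of the source annulus tends to infinity as $\delta\to0$. So we can embed the fixed annulus $\widehat{\mathbb C}\setminus(\Delta_{2\rho}\cup\iota\Delta_{2\rho})$ in it conformally and essentially. We use the inverse of this embedding, and interpolate only in the two remaining collars.

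Let $G$ be the resulting map on the set where it takes values in $\mathcal V$. This piece has degree $\deg Q$. By the estimates that gave (4.2), the pieces of Step 2 are disjoint and lie within $\delta^{0.04}$ of $9$.

*Step 3: completion.* The total degree so far is $d_0$. If $d>d_0$, add the disc $|z+9|\le1/2$, mapped onto $\mathcal V$ by a power map of degree $d-d_0$.

Each complementary component $\Omega$ of the union of the pieces is bounded by smooth curves, which cover $\partial\mathcal V$ with some degrees $m_i$. Extend $G$ to a quasiregular branched covering $\Omega\to\mathcal O$. To obtain one, restrict $\sum_i(z-z_i)^{-m_i}$ to the preimage of a large disc, postcompose with an inversion, and precompose with a diffeomorphism that matches the boundary values. For the component containing $\overline{\mathcal O}$, take this diffeomorphism conformal near $\overline{\mathcal O}$.

Now $G$ has degree $d$, is holomorphic on $\mathcal O$, and satisfies $G(\overline{\mathcal O})\subset\mathcal O$.

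*Step 4: straightening.* Every point of the two cutoff annuli or the two collars is mapped, in at most three steps, to a point at distance between $\rho^4$ and $\rho$ from $9$. Such a point lies in no piece, so it maps into $\mathcal O$. Thus each orbit visits the non-holomorphic set a uniformly bounded number of times. By Shishikura's surgery principle [Sh], a quasiregular map with this property is quasiconformally conjugate to a rational map $f$. Let $\Theta$ be this conjugacy composed with $T$.

The set $\mathcal B=\bigcup_nG^{-n}(\mathcal O)$ corresponds to the full basin of an attracting fixed point, so $\partial\mathcal B$ corresponds to the Julia set. By construction,
$$G^4\circ T=T\circ g\ \text{ on }A_0,\qquad G^3\circ T=T\circ g\ \text{ on }A_j\quad(j\ge1),$$
and these are first returns to $T(V)$. The circle $T(\partial V)$ lies in $\mathcal B$, and hence so does each $T(\partial A_j)$. It follows that $T$ maps each component $X$ of $\mathcal K$ onto a component of $\widehat{\mathbb C}\setminus\mathcal B$. Such components are mapped onto one another by $G$.

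If the itinerary of $X$ is not eventually periodic, then $T(X)$ is wandering. By Sullivan's no-wandering-domain theorem [Su] it has empty interior. So it is a component of $\partial\mathcal B$. ∎

## 5. Proof of (a)

For finite words $w$ in $\{0,1\}$, define univalent maps $\varphi_w:\mathbb D\to\mathbb D$ fixing $0$ by
$$\varphi_\emptyset=\mathrm{id},\qquad\varphi_{0w}(\zeta)=\varphi_w(\zeta^4)^{1/4},\qquad\varphi_{1w}(\zeta)=\big(a_1\,\xi(\varphi_w(\zeta^4))\big)^{1/4}.$$
Then
$$g_j(\Psi(\varphi_{jw}(\zeta)))=\Psi(\varphi_w(\zeta^4)).\tag{5.1}$$
The fourth-root transform preserves twistedness, since it divides the relevant argument by $4$. By Lemma 1(1) and induction, if $w$ ends in $1$ then $\varphi_w$ is twisted and has relatively compact image in $\mathbb D$.

Define annuli $Y_w\subset\varphi_w(\mathbb D)$ surrounding $0$ by
$$Y_\emptyset=\Psi^{-1}(V\setminus K),\qquad Y_{0w}=\{\zeta:\zeta^4\in Y_w\},\qquad Y_{1w}=\{\zeta:\zeta^4\in a_1\xi(Y_w)\}.$$
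We have $Y_{w0}\subset Y_w$ and $\overline{Y_{w1}}\subset Y_w$.

Let $\omega$ be a sequence with infinitely many $1$'s. The intersection $Y_\omega$ of the $Y_w$ over all prefixes $w$ of $\omega$ is a continuum surrounding $0$. The set $\Psi(Y_\omega)$ lies in a component $X_\omega$ of $\mathcal K$ with itinerary $\omega$. This component misses $K$, and $g$ maps it into the component associated with the shifted sequence. Let $\Omega_\omega$ be the component of $\mathbb C\setminus\Psi^{-1}(X_\omega)$ containing $0$.

Suppose $\omega$ begins with $w0^t$. If $\Psi(\varphi_w(\zeta))\in X_\omega$, then (5.1) gives $\Psi(\zeta^{4^{|w|+t}})\in V$. Hence
$$\varphi_w(\mathbb D_{r(t)})\subset\Omega_\omega\subset\varphi_w(\mathbb D),\qquad\text{where } r(t)\to1\text{ as }t\to\infty.$$
Normalize Riemann maps to fix $0$ with positive derivative. As $t\to\infty$, the Riemann map $\chi_\omega$ of $\Omega_\omega$ converges locally uniformly to that of $\varphi_w(\mathbb D)$, uniformly in the later symbols of $\omega$. So if $w$ ends in $1$ and $n$ is given, then for all large $t$,
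$$\sup_{\zeta\in\mathbb D}\Big|\arg\frac{\chi_\omega(\zeta)}\zeta\Big|>n\qquad\text{whenever $\omega$ begins with }w0^t.\tag{5.2}$$

Choose $\omega=1\,0^{t_1}1\,0^{t_2}1\cdots$ inductively. At step $n$, take $t_n\ge n$ so large that (5.2) holds with $t=t_n$ for every nonempty suffix $w$ of $1\,0^{t_1}\cdots0^{t_{n-1}}1$. Then $\chi_{\omega'}$ is twisted for every shift $\omega'$ of $\omega$.

The Riemann map of a complementary component of a locally connected continuum extends continuously to $\overline{\mathbb D}$, by the Carathéodory–Torhorst theorem. So no $X_{\omega'}$ is locally connected. By Proposition 5 and (F1), $\Theta(X_\omega)$ is a wandering Julia component, and no member of its grand orbit is locally connected.

There are infinitely many choices at each step, and therefore continuum many such components. Each grand orbit is countable, which proves (a). ∎

## 6. Proof of (b)

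From now on $Q=J_{(u,-u)}\circ J_p$. Lemma 1(2), applied to $\xi$, gives $L$ with $Q(e^L)=\Psi$. For $t\ge0$ put
$$\psi_t=\exp\big(4^{-t-1}(L+\log a_1)\big).$$
Each $\psi_t$ is twisted, with $\psi_t(\mathbb D)\Subset\mathbb D\setminus\{0\}$ and $\Psi\psi_t(\mathbb D)\Subset\operatorname{int}V$. Moreover,
$$g_1\circ g_0^t\circ\Psi\circ\psi_t=\Psi.$$

The compact set $\overline{\psi_t(\mathbb D)}$ separates $0$ from $\infty$. Otherwise $\arg$ would have a continuous, hence bounded, branch on it, whereas $\operatorname{Im}L$ is unbounded. In particular $\operatorname{diam}\Psi\psi_0(\mathbb D)\ge\operatorname{diam}K>1$.

Let $Z_t$ be the set of radial limits of $\psi_t$. It is dense in the continuum $\partial\psi_t(\mathbb D)$. Since $\inf|\psi_t|\to1$, the maximum principle gives two facts.

- **(M1)** If $h$ is holomorphic on $\mathbb D$ and $\operatorname{diam}h(\mathbb D)>1$, then $\operatorname{diam}h(Z_t)>1$ for all large $t$.
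- **(M2)** If $H$ is an unbounded real harmonic function on $\mathbb D$, then $H(Z_t)$ is dense in an interval whose length tends to infinity with $t$.

By (M1), choose $t_n\ge n$ successively so that each map
$$h_n=\Psi\circ\psi_0\circ\psi_{t_1}\circ\cdots\circ\psi_{t_n}$$
has image of diameter greater than $1$. There are continuum many such sequences. The set $E=\bigcap_nh_n(\mathbb D)$ lies in $\mathcal K$ and has itinerary $1\,0^{t_1}1\,0^{t_2}\cdots$.

By (4.2), the curve $\Psi(\{|\zeta|=r\})$ misses $\mathcal K$ whenever $r^{4^s}=\delta^{1.02}$ for an integer $s\ge1$. Choose such radii $r_n$ with $\overline{\psi_{t_{n+1}}(\mathbb D)}\subset\mathbb D_{r_n}$. Then $E$ is the nested intersection of the closed Jordan discs $h_n(\overline{\mathbb D_{r_n}})$, whose boundaries miss $\mathcal K$.

So $E$ is a full component of $\mathcal K$ of diameter at least $1$. By Proposition 5, $\Theta(E)$ is a wandering Julia component. Its images are full by (F2), and they are not points because $f$ is finite-to-one. ∎

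## 7. Proof of (c)

We choose the two pairs of critical values by perturbing them alternately. By [CPT], an example needs at least two full wandering components containing critical values, which is why we use two pairs.

A **branch** is a univalent map $h:\mathbb D_r\to\operatorname{int}V$, with $r\le1$, such that $g_{j_m}\circ\cdots\circ g_{j_1}\circ h=\Psi$ for some indices, and all shorter compositions $g_{j_i}\circ\cdots\circ g_{j_1}\circ h$ take values in $V$. We use three observations.

- Each $\Psi\circ\psi_t$ is a branch.
- If $h$ and $\Psi\circ\chi$ are branches and $\chi$ takes values in the domain of $h$, then $h\circ\chi$ is a branch.
- For every branch, $h(0)\notin\mathcal K$. Indeed, its orbit reaches a finite pole of $g_1$, which lies in no $A_j$.

Extend the notation periodically: $v^k=v^{k\bmod2}$, with $\epsilon_k=a_2^5$ for even $k$ and $\epsilon_k=a_3^5$ for odd $k$. Given an integer $s_k\ge0$, put $m_k=20\cdot4^{s_k}$ and
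$$\pi_k(\zeta)=J_{v^{k+1}}\big(\zeta^{m_k}/\epsilon_{k+1}\big),\qquad e_k(M)=\exp\frac{M+\log\epsilon_{k+1}}{m_k}.$$
On $\mathbb D$ we have $\pi_k=g_j\circ g_0^{s_k}\circ\Psi$ for the appropriate $j\in\{2,3\}$. By (4.1), $\pi_k^{-1}(V)$ lies in the annulus
$$N_k=\{\delta\le|\zeta^{m_k}/\epsilon_{k+1}|\le1/\delta\}\subset\mathbb D,$$
which tends to $\partial\mathbb D$ as $s_k\to\infty$.

**Proposition 6.** *There are $v\in\Lambda$, integers $s_k\ge k$, radii $r_k<1$, branches $h_k$ on $\mathbb D_{r_k}$ and branches $\varphi_k$ on $\mathbb D$ such that, for all $k\ge0$:*

1. *both points of $v^k$ lie in $h_k(\mathbb D_{r_k})$;*
2. *$h_{k+2}=\varphi_k\circ e_k\circ M_k$, where $M_k$ is holomorphic on $\mathbb D_{r_{k+2}}$ and $J_{v^{k+1}}(e^{M_k})=\varphi_{k+1}$;*
3. *$N_k\cap\overline{\mathbb D_{r_{k+1}}}=\emptyset$.*

*Proof.* At stage $n$ we have a ball $\Lambda_n\subset\Lambda$ and, for $k\le n+1$, branches $h_k$ and $\varphi_k=h_k\circ\psi_{t_k}$ depending holomorphically on $v\in\Lambda_n$. We require $\overline{\psi_{t_k}(\mathbb D)}\subset\mathbb D_{r_k}$, so that $\varphi_k$ is twisted by Lemma 1(1). Throughout $\Lambda_n$, condition (1) holds for $k\le n+1$, and conditions (2) and (3) hold for $k<n$.

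Write $z^k(v)\in\mathbb C^2$ for the pair $h_k^{-1}(v^k)$. We also maintain:

> **(T)** The map $(z^n,z^{n+1})$ is a local coordinate system at the centre of $\Lambda_n$. At this centre, $z^k\in Z_{t_k}\times Z_{t_k}$ for $k=n,n+1$.

*Stage 0.* By (M1), for large $t$ there is a pair of points of $Z_t$ whose images under $\Psi\psi_0$ are at distance greater than $1$. Use these images as both $v^0$ and $v^1$. Put $t_0=t_1=t$, and let $h_0=h_1$ be the restriction of $\Psi\psi_0$ to a sufficiently large disc.

*From stage $n$ to stage $n+1$.* Use the coordinates $(x,y)=(z^n,z^{n+1})$, and let $(x_*,y_*)$ be the centre. Take a ball $U\subset\mathbb C^2$ about $x_*$ so small that these coordinates are valid for $x$ in the doubled ball $2U$ and $y$ near $y_*$.

For $y=y_*$, the points of $v^{n+1}$ are radial limits of $\varphi_{n+1}$, so $\varphi_{n+1}$ omits them. Hence
$$J_{v^{n+1}}(e^M)=\varphi_{n+1}(\zeta)\tag{7.1}$$
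has a holomorphic solution $M(x,\zeta)$ on $2U\times\mathbb D$. By Lemma 1(2), $\operatorname{Im}M(x_*,\cdot)$ is unbounded. By (4.1), $|\operatorname{Re}M|\le\log(1/\delta)$. The Schwarz lemma therefore gives a constant $C$ with
$$|M(x,\zeta)-M(x_*,\zeta)|\le C\qquad(x\in\overline U,\ \zeta\in\mathbb D).\tag{7.2}$$

*Choice of $s_n$.* For $i=1,2$, let $x_{*,i}$ be the radial limit of $\psi_{t_n}$ at $e^{i\vartheta_i}$. Consider the set
$$R_i=\big\{M:\ |\operatorname{Re}M|\le\log(1/\delta),\ \ \operatorname{dist}(\operatorname{Im}M,\ m_n\vartheta_i+2\pi m_n\mathbb Z)\le C+2\big\}.$$
As $s_n\to\infty$, the set $e_n(R_i)$ tends to $e^{i\vartheta_i}$ nontangentially. By Lindelöf's theorem, a radial limit of a bounded holomorphic function is a nontangential limit. So we can fix $s_n\ge n$ so large that (3) holds for $k=n$ and
$$\psi_{t_n}(e_n(R_1))\times\psi_{t_n}(e_n(R_2))\subset\tfrac12U.\tag{7.3}$$

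*Choice of $t_{n+2}$.* By (M2), for $t_{n+2}$ large there is a pair $z_*$ of points of $Z_{t_{n+2}}$ with
$$\operatorname{dist}\big(\operatorname{Im}M(x_*,z_{*,i}),\ m_n\vartheta_i+2\pi m_n\mathbb Z\big)<1\qquad(i=1,2).\tag{7.4}$$
Fix $r_{n+2}<1$ with $\overline{\psi_{t_{n+2}}(\mathbb D)}\subset\mathbb D_{r_{n+2}}$.

For $y$ near $y_*$, the points of $y$ avoid $\psi_{t_{n+1}}(\overline{\mathbb D_{r_{n+2}}})$. So $M$ extends to a holomorphic solution $M_n(x,y,\zeta)$ of (7.1) for $\zeta\in\mathbb D_{r_{n+2}}$. Define $h_{n+2}$ by (2). It is a branch, because $\pi_n\circ e_n\circ M_n=\varphi_{n+1}$.

*Choice of the new centre.* For a pair $z$ near $z_*$, the equation $v^n=h_{n+2}(z)$ is equivalent to
$$x_i=\psi_{t_n}\big(e_n(M_n(x,y,z_i))\big)\qquad(i=1,2).$$
By (7.2)–(7.4), for $(y,z)$ near $(y_*,z_*)$ the right side maps $x\in U$ into $\frac12U$. It is therefore a strict contraction of the Kobayashi metric of $U$. So it has a unique fixed point $x(y,z)$, which is holomorphic in $(y,z)$.

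The map $(y,z)\mapsto(x(y,z),y)$ is a holomorphic right inverse of $(z^{n+1},z^{n+2})$. Hence (T) holds for stage $n+1$ at the point $(x(y_*,z_*),y_*)$. Let $\Lambda_{n+1}\Subset\Lambda_n$ be a small ball about this point on which the new branches are defined and (1) holds for $k=n+2$.

This completes the induction. Take $v\in\bigcap_n\Lambda_n$. ∎

Fix the data of Proposition 6, and put
$$O=\widehat{\mathbb C}\setminus V,\qquad C_k=\varphi_k(\mathbb D_{r_{k+1}}),\qquad D_k=h_{k+2}(\mathbb D_{r_{k+2}}).$$
By (2) and (3), these are three disjoint simply connected domains. By (1), $D_k$ contains both points of $v^k$.

On the compact set $\varphi_k(\pi_k^{-1}(V))$, the map $\Pi_k=\pi_k\circ\varphi_k^{-1}$ is an iterate of $g$. Rotating $\varphi_k^{-1}(D_k)$ by the $m_k$-th roots of unity and applying $\varphi_k$ gives domains $D_k^1=D_k,\dots,D_k^{m_k}$. Each is mapped onto $C_{k+1}$ by $\Pi_k$. Since $\varphi_{k+1}(0)\in C_{k+1}\setminus\mathcal K$, each $D_k^i$ contains a point outside $\mathcal K$.

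Say that a continuum *separates* a list of sets if they lie in pairwise different components of its complement.

**Lemma 7.** *If a continuum $Z$ separates $O,C_{k+1},D_{k+1}$, then $\Pi_k^{-1}(Z)$ contains a continuum that separates $O,C_k,D_k^1,\dots,D_k^{m_k}$.*

*Proof.* Write $J=J_{v^{k+1}}$, and join its critical values by an arc $\sigma\subset D_{k+1}$. Then $J^{-1}(\sigma)$ is a Jordan curve. Each of its sides contains one pole and is mapped homeomorphically onto $\widehat{\mathbb C}\setminus\sigma$.

Let $Z'$ be the lift of $Z$ to the side containing the lift $C'=e^{M_k}(\mathbb D_{r_{k+2}})$ of $C_{k+1}$. Then $Z'$ separates $0,\infty,C'$. Hence
$$Z''=\{\zeta:\zeta^{m_k}/\epsilon_{k+1}\in Z'\}\subset N_k$$
is connected. The complementary component of $Z'$ containing $C'$ is simply connected and omits $0,\infty$, so it has $m_k$ distinct lifts. By (3), $Z''$ therefore separates $\infty$, $\mathbb D_{r_{k+1}}$ and the $m_k$ lifts of $C'$. The continuum $\varphi_k(Z'')$ is as required. ∎

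For each $n$, the continuum $Y_{n,n}=\widehat{\mathbb C}\setminus(O\cup C_n\cup D_n)$ separates $O,C_n,D_n$. Applying Lemma 7 repeatedly gives continua $Y_{k,n}$ for $k<n$ that separate $O,C_k,D_k^1,\dots,D_k^{m_k}$ and satisfy $\Pi_k(Y_{k,n})\subset Y_{k+1,n}$.

Pass to a subsequence of $n$ along which $Y_{k,n}$ has a Hausdorff limit $Y_k$ for every $k$. Each $Y_k$ is a continuum disjoint from these open sets. It still separates them, because a path joining two of them meets every $Y_{k,n}$. Also $\Pi_k(Y_k)\subset Y_{k+1}$, so $Y_k\subset\mathcal K$.

Let $X_k$ be the component of $\mathcal K$ containing $Y_k$. Since each $D_k^i$ contains a point outside $\mathcal K$, the set $X_k$ has at least $m_k$ complementary components.

The itinerary of $X_0$ contains infinitely many nonzero symbols and all the blocks $0^{s_k}$, so it is not eventually periodic. By Proposition 5, $\Theta(X_0)$ is a wandering Julia component whose orbit passes successively through all the $\Theta(X_k)$. Since $m_k\to\infty$, (F2) shows that every member of this orbit has infinitely many complementary components. This proves (c). ∎
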